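\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\hyp}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathsf m}
\newcommand{\la}{\lessapprox}

\begin{document}

\title[Selberg's theorem with a polynomial gap]{Selberg's theorem for thin groups with a gap polynomial in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Selberg \cite{Sel} proved that the congruence covers of the modular surface have no Laplace eigenvalue in $(0,3/16)$. Bourgain, Gamburd and Sarnak \cite{BGS} obtained a uniform gap at square-free levels for subgroups of infinite index, with an unspecified dependence on the group. We bound this gap from below by a fixed power, a little larger than the cube, of the dimension of the limit set.

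Let $\Lambda\subset\SL_2(\Z)$ be finitely generated and non-elementary, and let $\delta$ be the Hausdorff dimension of its limit set. Put $G_q=\SL_2(\Z/q\Z)$, let $\Lambda(q)$ be the kernel of $\Lambda\to G_q$, and let $X(q)=\Lambda(q)\backslash\hyp$. Throughout, $q$ is square-free, and $q_{\le Q}$ is the product of its prime factors not exceeding $Q$. As in \cite{BGS} there are two cases.

When $\delta>\frac12$, the spectrum of $X(q)$ below $\frac14$ consists of finitely many eigenvalues, the smallest being $\lambda_0=\delta(1-\delta)$ \cite{LP}. The continuous spectrum starts at $\frac14$, so no gap can exceed $\frac14-\lambda_0$. In section \ref{s:eig} we show that, apart from finitely many levels, a fixed proportion of this is attained.

\begin{theorem}\label{t1}
There is an absolute constant $c>0$ with the following property. If $\delta>\frac12$ and $Q\ge Q_0(\Lambda)$, then for every square-free $q$ the surfaces $X(q)$ and $X(q_{\le Q})$ have the same eigenvalues, with multiplicities, in
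\[
\big[\,0,\ \lambda_0+c\,(\tfrac14-\lambda_0)\,\big].
\]
\end{theorem}

When $\delta\le\frac12$, resonances take the place of eigenvalues. In this case $\Lambda$ has no parabolic elements \cite{Bea}, and its torsion-free subgroups of finite index are Schottky groups \cite{But}. Set
\[
A_0=\frac{\log 2}{\log(5/4)}=3.1062\ldots
\]
Our main result, proved in section \ref{s:res}, holds for Schottky groups of every dimension.

\begin{theorem}\label{t2}
For every $A>A_0$ there is $c>0$, depending only on $A$, with the following property. Let $\Lambda\subset\SL_2(\Z)$ be a non-elementary Schottky group and let $Q\ge Q_0(\Lambda,A)$. For every square-free $q$ the surfaces $X(q)$ and $X(q_{\le Q})$ have the same resonances, with multiplicities, in the region
\[
\Re s\ \ge\ \delta-c\,\delta^{A}\,\frac{\log Q}{\log(Q+|\Im s|)}.
\]
\end{theorem}

In particular, if the prime factors of $q$ are large, the resonances of bounded height that $X(q)$ does not inherit from $X(1)$ satisfy $\Re s<\delta-c\,\delta^{3.11}$, with $c$ absolute.

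The results of \cite{BGS} have been extended to strips of infinite height and to arbitrary levels \cite{OW,BV,MOW}, and to higher dimensions (see \cite{Sar}), without an estimate for the gap. Explicit gaps were found by Gamburd \cite{Gam} for $\delta>\frac56$ and prime levels, and by Calder\'on and Magee \cite{CM} for Schottky groups with $\delta>\frac45$. Soares \cite{Soa} treats large $\delta$ and almost all prime levels under GRH. For prime levels Kowalski \cite{Kow} made the expansion theorem of Bourgain and Gamburd \cite{BG} explicit, with a bound that is exponentially small in the reciprocal of the parameter corresponding to $\delta$.

Both theorems follow from a statement about the finite groups $G_q$. Let $\PP_p=\PP^1(\F_{p^2})$ and $E(x,y)=\{g\in G_p: gx=y\}$ for $x,y\in\PP_p$. For $d\mid q$, a \emph{transporter modulo $d$} is a set
\[
\{g\in G_q:\ gx_p=y_p\text{ for all }p\mid d\},\qquad x_p,y_p\in\PP_p .
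\]
The \emph{level} of an irreducible unitary representation $\pi$ of $G_q$ is the least $d\mid q$ such that $\pi$ factors through $G_d$. We write $\pi(\mu)=\sum_g\mu(g)\pi(g)$.

\begin{theorem}\label{t3}
For every $A>A_0$ there is $c=c(A)>0$ with the following property. Let $0<\kappa\le\frac1{10}$ and let $q\ge q_0(A,\kappa)$ be square-free. Let $\mu$ be a complex measure on $G_q$ with $\|\mu\|_1\le1$, such that
\begin{equation}\label{nc}
|\mu|(E)\le q^{-\kappa}
\end{equation}
for every transporter $E$ modulo a divisor $d\ge q^{1/10}$ of $q$. Then $\|\pi(\mu)\|\le q^{-c\kappa^A}$ for every $\pi$ of level $q$.
\end{theorem}

The point is the power of $\kappa$. A saving that depends only on the non-concentration exponent goes back to \cite{BG,BGS10,Var,BGS}, and Theorem \ref{t1} uses no more than that. We invoke the earlier result (Lemma \ref{bb}) only with absolute values of the exponent, so that it affects $c$ but not $A$.

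For prime $q$ the proof exploits the fact that $a^{-1}b$ and $ba^{-1}$ are conjugate. Playing traces against centralizers is an idea of Helfgott \cite{Hel}; see also \cite{RS}. We count both by incidence geometry, using Rudnev's point-plane bound \cite{Rud} and the Szemer\'edi--Trotter theorem in positive characteristic \cite{Lew,MX}. The count is applied to the level sets of a matrix coefficient, which avoids the losses of the Balog--Szemer\'edi--Gowers theorem. For composite $q$ we split the primes into blocks on which the prime case gives equidistribution, and join the blocks at cubic cost. The cost of joining is absorbed because $A_0>3$.

By analogy with random covers \cite{MN}, one expects Theorem \ref{t2} to hold with $A=1$. We do not prove this. We also do not compute the constants $c$, or treat levels that are not square-free; a flattening theorem for such levels, without polynomial bounds, is given in \cite{Zha}.

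\section{Sums over norm balls}\label{s:ball}

In sections \ref{s:ball}--\ref{s:res} we assume Theorem \ref{t3}, and implied constants may depend on $\Lambda$ and $A$. Let $\Lambda_R$ be the set of $\gamma\in\Lambda$ of Euclidean norm $\|\gamma\|\le R$. Then $|\Lambda_R|\ll R^{2\delta}$ by \cite{Sul}. Put $\eta=c(A)(\delta/300)^A$, where we may assume $c(A)\le1$.

\begin{prop}\label{ball}
Let $q$ be large, $\pi$ of level $q$, and $q^{1/200}\le R\le q^{1/100}$. For any complex numbers $|a_\gamma|\le1$,
\[
\Big\|\sum_{\gamma\in\Lambda_R}a_\gamma\pi(\gamma)\Big\|\ll R^{2\delta}q^{-\eta}+R^{\delta+1/2}\log R .
\]
The last term may be omitted if $\Lambda$ has no parabolic elements.
\end{prop}

\begin{proof}
Let $a_0,a,a'\in\Lambda_R$ lie in one transporter modulo $d\ge q^{1/10}$. Then $u=a_0^{-1}a$ and $u'=a_0^{-1}a'$ have a common fixed point modulo each $p\mid d$, so $\tr[u,u']\equiv2\pmod d$. Since $|\tr[u,u']|\le2R^8$, we get $\tr[u,u']=2$. Hence $u$ and $u'$ have a common eigenvector. If it is rational, both are unipotent up to sign; otherwise its Galois conjugate is a second common eigenvector. In either case $u$ and $u'$ commute.

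So the transporter meets $\Lambda_R$ inside a single coset of the centralizer $C\subset\Lambda$ of a non-central element. Unless $C$ is parabolic, this coset contains $O(\log R)$ elements of $\Lambda_R$.

Suppose that $\Lambda$ has parabolic elements, so that $\delta>\frac12$. Choose a primitive vector $v\in\Z^2$ for each of the finitely many cusps, and let $C_v$ be its stabilizer in $\Lambda$, up to sign. A coset of a parabolic centralizer has the form $aC_vb$ with $a,b\in\Lambda$, and is determined by $\pm av$ and $\pm b^{-1}v$. Its elements have the form $\pm(ab+nN)$, where $n\in\Z$ and $\|N\|=Y:=|av|\,|b^{-1}v|$. It therefore contains $O(1+R/Y)$ elements of $\Lambda_R$.

Multiplying $a$ on the right by an element of $C_v$, we may arrange $\|a\|\ll|av|$. So $\Lambda v$ has $O(y^{2\delta})$ vectors of length at most $y$. A dyadic summation now shows that the cosets with $Y\le R^{1/2}$ contain in all
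\[
\ll R\cdot (R^{1/2})^{2\delta-1}\log R=R^{\delta+1/2}\log R
\]
elements of $\Lambda_R$. We estimate their contribution trivially.

In all cases, each transporter contains $O(R^\delta)$ of the remaining elements. After division by a suitable multiple of $R^{2\delta}$, Theorem \ref{t3} applies with $\kappa=\delta/300$.
\end{proof}

Write the permutation representation of $\Lambda$ as
\begin{equation}\label{dec}
\ell^2(\Lambda/\Lambda(q))=\ell^2(\Lambda/\Lambda(q_{\le Q}))\oplus\varrho .
\end{equation}
The left side embeds in $\ell^2(G_q)$, and $\varrho$ has no nonzero $\Lambda(q_{\le Q})$-invariant vector. Hence every irreducible constituent of $\varrho$ occurs in the restriction to $\Lambda$ of some $\pi$ whose level does not divide $q_{\le Q}$, and so exceeds $Q$. For Theorems \ref{t1} and \ref{t2} it is therefore enough to exclude the spectrum attached to a single $\pi$ of large level. We call that level $q$ again.

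\section{Eigenvalues when $\delta>\frac12$}\label{s:eig}

Take $A=4$, so that $\eta$ is bounded below by an absolute constant. Let $F$ be a vector-valued function on $\hyp$ with $F(\gamma z)=\pi(\gamma)F(z)$ for $\gamma\in\Lambda$, of norm one on $X(1)$. Suppose that $\Delta F=s(1-s)F$ with $\frac\delta2+\frac14\le s\le\delta$.

Each end of $X(1)$ embeds in the quotient of $\hyp$ by a cyclic group, where $\Delta\ge\frac14$. Let $\chi$ be a smooth cutoff supported in the ends and equal to $1$ outside a compact set $\mathcal K$. Then
\[
\tfrac14\|\chi F\|^2\le\|\nabla(\chi F)\|^2=s(1-s)\|\chi F\|^2+\int|\nabla\chi|^2|F|^2 .
\]
Since $s$ is bounded away from $\frac12$, it follows that $\int_{\mathcal K}|F|^2\gg1$.

Let $R$ be a small constant multiple of $q^{1/100}$, and let $\mathcal B$ be the operator of integration over hyperbolic balls of radius $\log R$. It is self-adjoint, and $F$ is an eigenfunction with eigenvalue $\gg R^s$. Hence
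\[
\|\mathcal B(1_{\mathcal K}F)\|\ge|\langle\mathcal B(1_{\mathcal K}F),F\rangle|\gg R^s .
\]
The kernel $k(z,w)$ of $\mathcal B^2$ is the area of the intersection of two such balls. It vanishes for $d(z,w)>2\log R$ and is $O(Re^{-d(z,w)/2})$. For $z,w$ in a fixed compact lift of $\mathcal K$ we have $e^{d(z,\gamma w)}\asymp\|\gamma\|^2$. Thus $k(z,\gamma w)\ll R/\|\gamma\|$, and $k(z,\gamma w)=0$ unless $\|\gamma\|\le q^{1/100}$.

We bound the terms with $\|\gamma\|\le q^{1/200}$ trivially, and apply Proposition \ref{ball} to the others in dyadic ranges. This gives
\[
R^{2s}\ll\sup_{z,w}\Big\|\sum_{\gamma\in\Lambda}k(z,\gamma w)\pi(\gamma)\Big\|\ll R^{2\delta}q^{-\eta}+R^{\delta+1/2}\log R .
\]
Consequently
\[
s\le\delta-\min\big(50\eta,\tfrac12(\delta-\tfrac12)\big)+o(1)\qquad(q\to\infty).
\]
So for large $q$ every eigenvalue $s(1-s)<\frac14$ attached to $\pi$, with $s>\frac12$, has $s-\frac12<(1-c)(\delta-\frac12)$, where $c>0$ is absolute. As $\frac14-s(1-s)=(s-\frac12)^2$, Theorem \ref{t1} follows.

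\section{Resonances and the congruence transfer operator}\label{s:res}

After a conjugation in $\SL_2(\mathbb R)$, the Schottky group $\Lambda$ has free generators $\gamma_a$, with $\gamma_{\bar a}=\gamma_a^{-1}$, and disjoint compact intervals $I_a\subset\mathbb R$, such that $\gamma_a$ maps the complement of $I_{\bar a}$ into $I_a$. For a reduced word $w$ write $w\to b$ if $wb$ is reduced. For a finite-dimensional unitary representation $\varrho$ of $\Lambda$ put
\[
\mathcal L_{s,\varrho}u(x)=\sum_{a\to b}\gamma_a'(x)^s\varrho(\gamma_a)^{-1}u(\gamma_ax),\qquad x\in I_b .
\]
We use the following facts; see \cite{Bor,JNS,MN}. On functions holomorphic in discs around the $I_a$, the operator $\mathcal L_{s,\varrho}$ is of trace class. Its determinant $\det(1-\mathcal L_{s,\varrho})$ is multiplicative under direct sums. For $\varrho=\ell^2(\Lambda/\Lambda(q))$ the determinant is the Selberg zeta function of $X(q)$, whose zeros in $\Re s>0$ are the resonances, with multiplicities.

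There are no resonances with $\Re s>\delta$, and $\log q/\log(q+|t|)$ increases with $q$. By \eqref{dec}, Theorem \ref{t2} thus reduces to the following lemma. The proof uses the decoupling of \cite[\S8]{BGS} and stopping times as in \cite{BD}.

\begin{lemma}
Let $q$ be large, $\pi$ of level $q$, and $s=\sigma+it$ with
\[
0\le\delta-\sigma\le\frac\eta8\,\frac{\log q}{\log(q+|t|)} .
\]
If $u$ is $C^1$ on $\bigcup I_a$ and $\mathcal L_{s,\pi}u=u$, then $u=0$.
\end{lemma}

\begin{proof}
For $w\to b$ the pole of $\gamma_w$ lies in an interval other than $I_b$. Hence
\[
\gamma_w'\asymp\|\gamma_w\|^{-2},\qquad|(\log\gamma_w')'|\ll1\qquad\text{on }I_b .
\]
Let $W(R)$ be the set of reduced words with $\|\gamma_w\|\ge R$ whose nonempty proper suffixes all have norm less than $R$. These words have norm $\asymp R$, and there are $O(R^{2\delta})$ of them. Iterating the equation for $u$ gives
\begin{equation}\label{stop}
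u(x)=\sum_{w\in W(R),\ w\to b}\gamma_w'(x)^s\pi(\gamma_w)^{-1}u(\gamma_wx),\qquad x\in I_b .
\end{equation}
Differentiating, we get
\[
\|u'\|_\infty\ll R^{2(\delta-\sigma)}\big(|s|\,\|u\|_\infty+R^{-2}\|u'\|_\infty\big).
\]
A large fixed $R$ yields $\|u'\|_\infty\ll|s|\,\|u\|_\infty$.

Now apply \eqref{stop} with $R_2=q^{1/150}$, and then to each term with $R_1=q+|t|$:
\[
u(x)=\sum_{v\in W(R_1)}\ \sum_{w\in W(R_2)}\gamma_{vw}'(x)^s\,\pi(\gamma_w)^{-1}\pi(\gamma_v)^{-1}u(\gamma_{vw}x),
\]
where only reduced words $vwb$ occur. For fixed $v$ the points $\gamma_{vw}x$ lie in one $I_a$, within $O(R_1^{-2})$ of one another. We replace them by a single point, which changes the value of $u$ by $O(q^{-1}\|u\|_\infty)$.

The coefficients are $O((R_1R_2)^{-2\sigma})$. Proposition \ref{ball}, applied to the adjoint of the sum over $w$, gives
\[
\|u\|_\infty\ll(R_1R_2)^{2(\delta-\sigma)}(q^{-\eta}+q^{-1})\|u\|_\infty\ll q^{-\eta/2}\|u\|_\infty .
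\]
Hence $u=0$ when $q$ is large.
\end{proof}

\section{Incidences and quotient sets}\label{s:inc}

The rest of the paper is devoted to Theorem \ref{t3}. In this section $p$ is odd and all constants are absolute. We need two incidence theorems.

The first is due to Lewko \cite[Theorem 1]{Lew}; see also \cite{MX}. In a plane over a field of characteristic $p$, any $n\le p$ points and $N$ lines have $O((nN)^{2/3}+n+N)$ incidences. By a generic projection over $\overline\F_p$ it follows that, for $n\le p$ points of $\PP^3(\F_p)$ and $j\ge2$,
\begin{equation}\label{st}
\#\{\text{lines containing at least $j$ of the points}\}\ll n^2j^{-3}+nj^{-1}.
\end{equation}

The second is the dual form of Rudnev's theorem \cite[Theorem 3]{Rud}. Take at most $n\le p$ points and at most $n$ planes in $\PP^3(\F_p)$, with at most $k$ of the points on any line. Then
\begin{equation}\label{pp}
\#\{\text{incidences}\}\ll n^{3/2}+kn .
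\end{equation}

\begin{prop}\label{pairs}
There is $c_0>0$ with the following property. Let $0<\theta\le1$, and let $X\subset G_p$ have $n\le p$ elements, at most $c_0\theta n$ of which lie in any $E(x,y)$. Let $U,V\subset G_p$. If at least $\theta n^2$ pairs $(a,b)\in X^2$ satisfy $a^{-1}b\in U$ and $ba^{-1}\in V$, then
\[
|U|\,|V|\gg\theta^4n^{5/2}.
\]
\end{prop}

\begin{proof}
Put $\tau=\max|X\cap E(x,y)|/n$, so that $1/n\le\tau\le c_0\theta$. We map $G_p$, two-to-one, into the projective space of $2\times2$ matrices.

By a \emph{line} of $G_p$ we mean a coset $aC(u)$ of the centralizer of a non-central element $u$. It is the intersection of $G_p$ with the span of $a$ and $au$. Two elements $a\ne\pm b$ lie on the unique line $aC(a^{-1}b)$. Since $u$ fixes a point of $\PP_p$, every line is contained in some $E(x,y)$.

Let $k\ge4$. Summing \eqref{st} over dyadic $j$ between $k/2$ and $\tau n$, we see that the number of pairs $(a,b)\in X^2$ with $a=\pm b$, or whose line contains at least $k$ elements of $X$, is
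\begin{equation}\label{beck}
\ll n^2(k^{-1}+\tau).
\end{equation}

We claim next that, for $\mathcal T\subset\F_p$ with $|\mathcal T|\le\sqrt n$,
\begin{equation}\label{trace}
\#\{(a,b)\in X^2:\tr(a^{-1}b)\in\mathcal T\}\ll n^2\big(\tau+|\mathcal T|^{1/2}n^{-1/4}\big).
\end{equation}
Partition $X$ greedily into sets $X_0,X_1,\dots$, where each $X_i$ with $i\ge1$ lies on a line and has at least $\sqrt n$ elements, and $X_0$ has fewer than $\sqrt n$ elements on every line.

Let $X_i\subset b_0C(u)$, and let $x,x'$ be the fixed points of $u$, which may coincide. If $gx\ne x'$, the function $z\mapsto\tr(gz)$ is at most two-to-one on $C(u)$. Indeed, in a suitable basis it is either $g_{11}\lambda+g_{22}\lambda^{-1}$ with $g_{11}\ne0$, or $\pm(\tr g+g_{21}\lambda)$ with $g_{21}\ne0$. Take $g=a^{-1}b_0$. For all but $\tau n$ elements $a\in X$, at most $2|\mathcal T|\le2|\mathcal T||X_i|/\sqrt n$ elements $b\in X_i$ are counted in \eqref{trace}. As $\tr(a^{-1}b)=\tr(b^{-1}a)$, this disposes of all pairs outside $X_0^2$.

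For the pairs in $X_0^2$, the Cauchy--Schwarz inequality reduces \eqref{trace} to
\[
\#\{(a,a',b)\in X_0^3:\tr(b^{-1}(a-a'))=0\}\ll n^{5/2}.
\]
There are at most $3n^2$ triples with $a=a'$ or $b=\pm a'$, and we discard them.

Fix $a'$. If $\det(a-a')\ne0$, then $a$ is determined by the direction of $a-a'$, because the affine line through $a$ and $a'$ meets $G_p$ in just these two points. Now $b^{-1}$ is the adjugate of $b$, which is linear in $b$. So these $a$ define distinct planes, and \eqref{pp} with $k=\sqrt n$ bounds the number of pairs $(a,b)$ by $O(n^{3/2})$.

If $\det(a-a')=0$, then $a=a'(1+N)$ with $N\ne0$ nilpotent, and the equation says that $b^{-1}a'$ preserves $\ker N$. Given $a'$ and $b$, there are at most two choices of $\ker N$. Each confines $a$ to a line, which leaves at most $2\sqrt n$ choices of $a$. This proves \eqref{trace}.

Take $k=C/\theta$ and $l=\lfloor\theta^2\sqrt n/C\rfloor$ with $C$ a large constant, and then take $c_0$ small. Let $\mathcal T$ consist of the $l$ values of the trace that are most frequent in $V$. Removing the pairs counted in \eqref{beck} and \eqref{trace}, we keep at least $\theta n^2/2$ of the given pairs.

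For these pairs put $u=a^{-1}b$ and $v=ba^{-1}=aua^{-1}$. Since $\tr v=\tr u\notin\mathcal T$, there are at most $|V|/(l+1)$ possibilities for $v$ once $u$ is given. All $a$ producing a given $(u,v)$ lie on one coset of $C(u)$. This coset is the line through $a$ and $b=au$, so there are at most $k$ of them. Hence $\theta n^2/2\le k|U||V|/(l+1)$, which is the assertion.
\end{proof}

\section{Expansion for prime moduli}\label{s:prime}

From now on implied constants may depend on $A$, but not on $\kappa$. We use the following known result, which rests on \cite{BG,BGS10,Var}.

\begin{lemma}[{\cite[\S7, Lemma 2]{BGS}}]\label{bb}
For every $\kappa_0>0$ there are $\kappa_1,C>0$ with the following property. Let $\nu$ be a probability measure on $G_q$, with $q$ square-free. Suppose that for each divisor $d>1$ of $q$, the reduction of $\nu$ modulo $d$ gives mass less than $d^{-\kappa_0}$ to every coset of every subgroup of $G_d$ whose projections to the $G_p$, $p\mid d$, are all proper. Then $\|\pi(\nu)\|\le Cq^{-\kappa_1}$ for every $\pi$ of level $q$.
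\end{lemma}

For a probability measure $\nu$ on $G_p$ put
\[
\beta(\nu)=\max_{x,y\in\PP_p}\nu(E(x,y)),\qquad\check\nu(g)=\nu(g^{-1}).
\]
Then $\|\nu\|_\infty\le\beta(\nu)=\beta(\check\nu)$. Convolution with a probability measure, on either side, does not increase $\beta$.

\begin{theorem}\label{prime}
Let $A>A_0$, $0<\kappa\le1$ and $p\ge p_0(A,\kappa)$. If $\sigma$ is a probability measure on $G_p$ with $\beta(\sigma)\le p^{-\kappa}$, then $\|\pi(\sigma)\|\le p^{-c\kappa^A}$ for every nontrivial irreducible $\pi$, where $c=c(A)>0$. Consequently a convolution of at least $(3/c)\kappa^{-A}$ such measures, not necessarily equal, is bounded pointwise by $2/|G_p|$.
\end{theorem}

Put $\alpha=1/A$, so that $2^\alpha<\frac54$. Fix $0<\varepsilon\le\frac1{10}$ with
\begin{equation}\label{eps}
\tfrac52-\varepsilon>2(2+2\varepsilon)^\alpha ,
\end{equation}
and set $B=200/\varepsilon$. Let $\mu=\check\sigma*\sigma$, and define $\ell(k)$ by
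\[
\beta(\mu^{*k})=p^{-\ell(k)} .
\]
Then $\ell$ is non-decreasing and $\ell(1)\ge\kappa$.

The measure $\mu$ acts on $\ell^2(\PP_p)$ as a positive semidefinite, doubly stochastic matrix $\mathcal M$, and $\mu^{*k}(E(x,y))=\mathcal M^k(x,y)$. The largest entry of $\mathcal M^k$ lies on the diagonal, and $\mathcal M^k(x,x)^{1/k}$ is non-decreasing in $k$. So $\ell(k)/k$ is non-increasing. The next lemma says that it can fall substantially only when $\ell$ is already large.

\begin{lemma}\label{drop}
Let $1\le k\le K$ be integers and let $p$ be large in terms of $A,\kappa,K$. If $\ell(K)\le\frac1{13}$ and $\ell(k)/k\ge2B\,\ell(K)/K$, then $\ell(K)\gg\kappa k^\alpha$.
\end{lemma}

\begin{proof}
We may assume $k\ge20$. Write $\ell=\ell(K)$, $\rho=2\ell/K$ and $\xi=p^{-\rho}$. Since $\rho\ge2\kappa/K$, the number $\xi$ tends to zero like a power of $p$. The hypothesis gives
\begin{equation}\label{lin}
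\ell(j)\ge Bj\rho\qquad(1\le j\le k).
\end{equation}

\emph{Step 1: an almost invariant function with small support.}
Choose $x$ with $\mathcal M^K(x,x)=p^{-\ell}$. Let $W$ be the set of $y$ such that $\mathcal M^j(x,y)\ge p^{-\ell}/(2K)$ for some $0\le j\le K$. Then $|W|\le2K(K+1)p^\ell\le p^{2\ell}$.

Among the paths of length $K$ from $x$ to $x$, those outside $W$ at a given time have total weight at most $p^{-\ell}/(2K)$. So the paths that stay in $W$ have weight at least $p^{-\ell}/2\ge\xi^K$. The Perron eigenvector of the restriction of $\mathcal M$ to $W$ is therefore a unit vector $f\ge0$, supported on $W$, with
\[
\mathcal Mf\ge\xi f\quad\text{pointwise}.
\]
By \eqref{lin},
\[
f(y)^2\le\xi^{-2k}(\mathcal M^kf(y))^2\le\xi^{-2k}\mathcal M^{2k}(y,y)\le\xi^{(B-2)k}.
\]

Put $\phi(g)=\langle gf,f\rangle$. Then $0\le\phi\le1$ and $\phi(g^{-1})=\phi(g)$. For integers $2\le t\le k$ let
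\[
Y_t=\{g\in G_p:\phi(g)\ge\xi^t\},\qquad H(t)=\log_p|Y_t| .
\]
Since $\phi(g)\le|gW\cap W|\,\|f\|_\infty^2$, every $g\in Y_t$ maps at least three points of $W$ into $W$. The images of three points determine $g$ up to sign. Hence $|Y_t|\le2|W|^6$, and
\begin{equation}\label{up}
H(t)\le13\ell\le1 .
\end{equation}
In the other direction, $\int\phi\,d\mu^{*(t-1)}\ge\xi^{t-1}$ gives $\mu^{*(t-1)}(Y_t)\ge\xi^t$. Thus $H(t)\ge\ell(t-1)-t\rho$, and \eqref{lin} yields
\begin{equation}\label{low}
H(t)\ge\tfrac12\ell(t-1)\ge\max\big(\tfrac12\kappa,\ \tfrac14Bt\rho\big).
\end{equation}

\emph{Step 2: a subset that is not concentrated.}
Let $2\le t\le k/10$, $j=\lceil\varepsilon t\rceil$ and $r=t+j+1$. Then $r\le2t$ and $Bj\ge7r$. Let $\nu$ be the law of $ag$, where $a$ is uniform on $Y_t$ and $g$ is independent with law $\mu^{*j}$. Then
\[
\|\nu\|_\infty\le|Y_t|^{-1},\qquad\beta(\nu)\le\xi^{7r},\qquad\int\phi\,d\nu=\E\langle a\mathcal M^jf,f\rangle\ge\xi^{r-1}.
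\]
In particular $\nu(Y_r)\ge\xi^{r-1}/2$.

The atoms of $\nu$ smaller than $p^{-4}$ have total mass at most $p^{-1}$, and $p^{-1}\le\xi^r$ by \eqref{lin}. Dyadic pigeonholing gives a set $X\subset Y_r$, on which $\nu$ varies by a factor of at most two, with $\nu(X)\ge2\xi^r$. The uniform measure on $X$ is then at most $\xi^{-r}\nu$. Together with \eqref{up} this gives
\begin{equation}\label{X}
\xi^r|Y_t|\le|X|\le p,\qquad|X\cap E(x,y)|\le\xi^{6r}|X|\quad\text{for all }x,y .
\end{equation}

\emph{Step 3: growth of the level sets.}
Let $a,b$ be independent and uniform on $X$, and put $\Phi=\E(af\otimes a^{-1}f)$. Then $\langle\Phi,f\otimes f\rangle=\E\phi(a)^2\ge\xi^{2r}$, so that
\[
\E\,\phi(a^{-1}b)\phi(ba^{-1})=\|\Phi\|^2\ge\xi^{4r}.
\]
Hence $\phi(a^{-1}b)\phi(ba^{-1})\ge\xi^{4r+1}$ for a proportion at least $\xi^{4r}/2$ of the pairs. Each such pair has $a^{-1}b\in Y_{t_1}$ and $ba^{-1}\in Y_{t_2}$ for some integers $t_1,t_2\ge2$ with $t_1+t_2\le4r+5$; note that $t_i\le10t\le k$. One choice of $(t_1,t_2)$ serves for a proportion at least $\theta=\xi^{5r}$ of all pairs.

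By \eqref{X}, Proposition \ref{pairs} applies. It gives $|Y_{t_1}||Y_{t_2}|\ge\xi^{23r}|Y_t|^{5/2}$. By \eqref{low} we have $23r\rho\le\varepsilon H(t)$. Also $r\le(1+\varepsilon)t+2$. Therefore
\begin{equation}\label{grow}
\begin{gathered}
H(t_1)+H(t_2)\ge(\tfrac52-\varepsilon)H(t),\\
(t_1+7)+(t_2+7)\le4(1+\varepsilon)(t+7).
\end{gathered}
\end{equation}

\emph{Step 4: conclusion.}
Let $D>0$ be the maximum of $H(t)/(t+7)^\alpha$ over $2\le t\le k$, and let $t$ attain it. If $t\le k/10$, then \eqref{grow} and concavity give
\[
(\tfrac52-\varepsilon)D(t+7)^\alpha\le D\big((t_1+7)^\alpha+(t_2+7)^\alpha\big)\le2(2+2\varepsilon)^\alpha D(t+7)^\alpha ,
\]
contrary to \eqref{eps}. So $t>k/10$. Now \eqref{low} and \eqref{up} give
\[
\kappa\ll H(2)/9^\alpha\le D\ll\ell/k^\alpha .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
Fix an integer $C\ge2$ with $C/(2B)\ge C^\alpha$. We claim that, for a small $c_1=c_1(A)>0$ and $k=1,C,C^2,\dots$,
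\[
\ell(k)\ge\min\big(\tfrac1{13},\ c_1\kappa k^\alpha\big).
\]
This holds for $k=1$. Suppose that it holds for $k$, put $K=Ck$, and assume $\ell(K)<\frac1{13}$. Then either $\ell(K)\ge C\ell(k)/(2B)\ge C^\alpha\ell(k)$, or Lemma \ref{drop} applies. In both cases the claim holds for $K$.

After a number of steps bounded in terms of $A$ and $\kappa$, we reach $K\ll\kappa^{-A}$ with $\beta(\mu^{*K})\le p^{-1/13}$. By Dickson's classification, every proper subgroup of $G_p$ has a subgroup of index at most $120$ that fixes a point of $\PP_p$. So Lemma \ref{bb} applies to $\mu^{*K}$ with $\kappa_0=\frac1{14}$. It gives
\[
\|\pi(\sigma)\|^{2K}=\|\pi(\mu^{*K})\|\le p^{-\kappa_1/2},
\]
which is the first assertion. The convolution in the second assertion has norm at most $p^{-3}$ on functions of mean zero. It therefore differs from $1/|G_p|$ by at most $p^{-3}$ at each point.
\end{proof}

\section{Joining coprime moduli}\label{s:glue}

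In the last two sections $A$ and $\kappa$ are fixed and $q\to\infty$. We write $Y\la Z$ for $Y\le q^{o(1)}Z$, with $o(1)$ depending only on $A$ and $\kappa$. For example $C^{\omega(q)}\la1$ for bounded $C$, where $\omega(q)$ is the number of prime factors of $q$.

We have $|G_d|\asymp d^3$, and a proper subgroup of $G_p$ has index at least $p$. By Frobenius' bound, a representation of level $d$ has dimension at least $d/3^{\omega(d)}$.

Call a nonnegative measure on $G_q$ \emph{flat modulo $d$} if every residue class modulo $d$ has mass $\la d^{-3}$. This property survives convolution with measures of mass at most one.

The following lemma combines the multiplicity argument of Sarnak and Xue \cite{SX} with the boosting of uniformity in \cite{GV,DLV}.

\begin{lemma}\label{glue}
Let $q_1,\dots,q_M$ be pairwise coprime divisors of $q$, with $M$ bounded in terms of $\kappa$. Let $\nu\ge0$ be a symmetric measure on $G_q$, of mass at most one, that is flat modulo each $q_i$. Then $\nu^{*n}$ is flat modulo $q_1\cdots q_M$ for $n\ge CM^3$, where $C$ is absolute.
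\end{lemma}

\begin{proof}
Adding factors $q_i=1$, we may assume $M\ge3$. We work modulo $q_1\cdots q_M$. Let $\nu_i$ be the reduction of $\nu$ modulo $q_i$, and $u_i$ the uniform measure on $G_{q_i}$. Choose $2\le\Theta\la1$ with $\nu_i\le\Theta u_i$ for all $i$, and put $z=1-\|\nu\|_1/\Theta$. The symmetric probability measure
\[
\frac\nu\Theta+z\bigotimes_{i=1}^M\frac{u_i-\nu_i/\Theta}{z}
\]
is uniform modulo each $q_i$, and dominates $\nu/\Theta$. Only boundedly many convolutions will be taken, so we may replace $\nu$ by this measure.

For $d\mid q_1\cdots q_M$ put
\[
S(d,n)=|G_d|\,\|\nu^{*n}\bmod d\|_2^2=\sum_{e\mid d}S^*(e,n),
\]
where
\[
S^*(e,n)=\sum_{\pi\text{ of level }e}(\dim\pi)\tr\big(\pi(\nu)^{2n}\big).
\]
The operators $\pi(\nu)$ are self-adjoint contractions, so $S^*(e,n)$ is nonnegative and non-increasing in $n$. Let $n_m=n_3\binom m3$, with $n_3$ a large absolute integer. We show by induction on $m\ge3$ that $S^*(e,n_m)\la1$ whenever $e$ shares a factor with at most $m$ of the $q_i$. The same bound then holds for $S(e,n_m)$.

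Let $m=3$. Every divisor $d>1$ of $e$ has $(d,q_i)\ge d^{1/3}$ for some $i$. So a coset as in Lemma \ref{bb} has mass at most $d^{-1/3}$, and that lemma applies with $\kappa_0=\frac14$. It gives $S^*(e,n_3)\le e^3(Ce^{-\kappa_1})^{2n_3}\ll1$.

Suppose now that $e$ shares a factor with $m+1$ of the $q_i$. Dividing $e$ by the smallest of the corresponding factors $(e,q_i)$, we obtain $e'\ge e^{m/(m+1)}$ to which the inductive hypothesis applies. Therefore
\[
S^*(e,n_m)\le S(e,n_m)\le\frac{|G_e|}{|G_{e'}|}\,S(e',n_m)\la e^{3/(m+1)} .
\]
By the bound on dimensions, every $\pi$ of level $e$ satisfies
\[
\|\pi(\nu)\|^{2n_m}\la e^{-(m-2)/(m+1)} .
\]
Since $n_{m+1}-n_m=3n_m/(m-2)$, these two estimates give $S^*(e,n_{m+1})\la1$. This completes the induction. Finally, $\|\nu^{*2n_M}\|_\infty\le\|\nu^{*n_M}\|_2^2$.
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s:sqf}

We reveal the residues of a random element one prime at a time, as in \cite{BGS10,Var}. The uniform measure gives mass at most $1/d$ to a transporter modulo $d$. After adding a multiple of it to $|\mu|$ and halving $\kappa$, we may assume that $|\mu|\le\m$, where $\m$ is a probability measure satisfying \eqref{nc}.

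Let $\mathcal H=\{2,1,\frac12,\dots,h_0\}$, where $\kappa/8<h_0\le\kappa/4$, and put $L=|\mathcal H|\ll\log(1/\kappa)$. Choose $p_0=p_0(A,\kappa)$ so large that Theorem \ref{prime} holds for $p\ge p_0$ with each of the exponents $h/6$, $h\in\mathcal H$, and so that Lemma \ref{cells} below holds. Let $q'$ be the product of the primes $p\ge p_0$ dividing $q$. Then $q\la q'$.

\subsection{Cells}
A conditional distribution at $p$ may well be concentrated on a transporter. We split it into pieces on which any such concentration is exact. This is the greedy selection of spread subfamilies used in \cite{ALWZ}.

\begin{lemma}\label{cells}
Let $\sigma$ be a probability measure on $G_p$, with $p\ge p_0$. The set $\{g:0<\sigma(g)<p^{-h_0}\}$ can be partitioned into \emph{cells} and a \emph{remainder} $\mathcal N$, with the following properties.
\begin{enumerate}
\item $\sum_{g\in\mathcal N}\sigma(g)^{7/8}\le1$.
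\item Each cell has a \emph{type} $h\in\mathcal H$, and $\sigma(g)\ge p^{-2h}$ on it.
\item For each cell there is a set $Z$ of at most two pairs $(x,y)$ such that the cell is contained in $E(x,y)$ for $(x,y)\in Z$, while every other $E(x,y)$ has conditional probability at most $p^{-h/6}$ on the cell.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $h\in\mathcal H$, and start with $Y=\{g:p^{-2h}\le\sigma(g)<p^{-h}\}$. Suppose that $\sigma(Y)>2p^{-h/2}$. Among the sets $Z$ of at most three pairs with distinct first coordinates, choose one maximizing
\[
p^{h|Z|/6}\,\sigma(Y\cap E_Z),\qquad E_Z=\bigcap_{(x,y)\in Z}E(x,y).
\]
For $|Z|=3$ this quantity is at most $2p^{-h/2}$, which is less than its value at $Z=\emptyset$. So $|Z|\le2$, and $Y\cap E_Z$ satisfies (3) by maximality. Declare it a cell of type $h$, remove it from $Y$, and repeat.

What is finally left of $Y$ contributes at most $2p^{-h/4}$ to the sum in (1). The elements with $\sigma(g)<p^{-4}$ contribute at most $p^{-1/2}$. These sets make up $\mathcal N$, and (1) holds when $p$ is large.
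\end{proof}

We fix one such partition for each $\sigma$. Observe the following. Let $a,b\in G_p$ be independent, each distributed according to a measure conditioned on one of its cells of type $h$, with sets $Z$ and $Z'$. Call $\gamma\in G_p$ \emph{bad} for these cells if $\gamma x=y'$ for some $(x,y)\in Z$ and $(x',y')\in Z'$. If $\gamma$ is not bad, then
\begin{equation}\label{esc}
\beta(\text{law of }a\gamma^{-1}b)\le p^{-h/6}.
\end{equation}
Indeed, consider the event $a\gamma^{-1}bx'=y$. If $x'$ is not a first coordinate in $Z'$, condition on $a$ and use (3). If $y$ is not a second coordinate in $Z$, condition on $b$ and use (3). In the remaining case the event is empty, because $\gamma$ is not bad.

\subsection{Blocks of primes}
Let $r\mid q'$ with $r\ge q^{1/10}$, and let $g$ have law $\m$. For $p\mid r$, let $\sigma_{r,p,g}$ be the conditional law of $g\bmod p$ given the residues of $g$ modulo the smaller primes dividing $r$. Put $J_p=-\log\sigma_{r,p,g}(g\bmod p)$. A residue class modulo $r$ lies in a transporter, so \eqref{nc} gives
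\[
\sum_{p\mid r}J_p\ge\kappa\log q .
\]

Let $J^*$ be the part of this sum coming from the primes at which $g$ lies in the remainder of $\sigma_{r,p,g}$. By (1) and successive conditioning, $\E e^{J^*/8}\le2^{\omega(q)}$. Call $g$ \emph{exceptional} if $J^*>\frac\kappa4\log q$ for some $r$. By Markov's inequality the exceptional set has measure $\la q^{-\kappa/32}$.

The primes with $J_p\le h_0\log p$ contribute at most $\frac\kappa4\log q$ to the sum. So if $g$ is not exceptional, the primes at which $g$ lies in a cell contribute at least $\frac\kappa2\log q$. By (2) there is then $h\in\mathcal H$ such that the product $d$ of the primes at which $g$ lies in a cell of type $h$ satisfies
\begin{equation}\label{size}
\log d\ge\frac{\kappa}{4Lh}\log q .
\end{equation}

Apply this to $r_1=q'$ to obtain $(d_1,h_1)$, then to $r_2=r_1/d_1$, and so on, for as long as $r_j\ge q^{1/10}$. We obtain a \emph{pattern} $(d_j,h_j)_{j\le M}$ with $d_1\cdots d_M>q'q^{-1/10}$. By \eqref{size}, each $h$ occurs at most $4Lh/\kappa$ times among the $h_j$. In particular $M$ is bounded, and the number of patterns is $\la1$.

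Let $X$ be the set of non-exceptional $g$ with a given pattern, and put $T=\pi(1_X\mu)$. It remains to estimate $\|T\|$. We have
\[
\|T\|^3=\|TT^*T\|,\qquad TT^*T=\sum_{a,\gamma,b\in X}\mu(a)\overline{\mu(\gamma)}\mu(b)\,\pi(a\gamma^{-1}b).
\]
For $p\mid d_j$, the residues of $a$ and $b$ lie in cells of type $h_j$ of $\sigma_{r_j,p,a}$ and $\sigma_{r_j,p,b}$. Let $e(a,\gamma,b)$ be the product of the primes $p\mid d_1\cdots d_M$ at which $\gamma$ is bad for these cells.

Given $a$ and $b$, the condition $e(a,\gamma,b)\ge q^{1/10}$ confines $\gamma$ to at most $5^{\omega(q)}$ transporters to which \eqref{nc} applies. So these triples contribute $\la q^{-\kappa}$ to $\|TT^*T\|$.

For $e<q^{1/10}$ let $\Omega_e$ be the set of triples with $e(a,\gamma,b)=e$, and let $T_e$ be their contribution. Let $\nu_e$ be the image of the restriction of $\m^{\otimes3}$ to $\Omega_e$ under $(a,\gamma,b)\mapsto a\gamma^{-1}b$. Put $\nu=\check\nu_e*\nu_e$.

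\subsection{Flatness on one block}
We claim that $\nu^{*K}$ is flat modulo $d_j'=d_j/(d_j,e)$ for some $K\ll h_j^{-A}$.

Take $2K$ independent triples $(a_i,\gamma_i,b_i)$ with law $\m^{\otimes3}$. Put $w_i=a_i\gamma_i^{-1}b_i$ and
\[
w=w_1^{-1}w_2\cdots w_{2K-1}^{-1}w_{2K}.
\]
The mass that $\nu^{*K}$ gives to the class of $g_0$ modulo $d_j'$ is the probability that all the triples lie in $\Omega_e$ and $w\equiv g_0\pmod{d_j'}$.

For $p\mid d_j'$ let $\mathcal F_p$ be generated by the following data: all the $\gamma_i$; the residues of all the $a_i,b_i$ modulo the primes of $r_j$ smaller than $p$; and, for each $a_i$ and $b_i$, the cell (if any) containing its residue modulo $p$, in the partition attached to $r_j$. These $\sigma$-algebras increase with $p$, and $w\bmod p$ is measurable with respect to the later ones.

Let $\mathcal G_p\in\mathcal F_p$ be the event that all these cells exist and have type $h_j$, and that no $\gamma_i$ is bad at $p$ for the cells of $a_i$ and $b_i$. This event holds whenever all the triples lie in $\Omega_e$.

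On $\mathcal G_p$, conditionally on $\mathcal F_p$, the $w_i\bmod p$ are independent and satisfy \eqref{esc} with $h=h_j$. By Theorem \ref{prime}, for a suitable $K\ll h_j^{-A}$ the conditional probability that $w\equiv g_0\pmod p$ is at most $2/|G_p|$. Multiplying over $p\mid d_j'$ proves the claim.

\subsection{Conclusion}
Fix $h\in\mathcal H$, and apply Lemma \ref{glue} to the $d_j'$ with $h_j=h$. It shows that $\nu^{*n}$ is flat modulo their product for some
\[
n\ll h^{-A}(Lh/\kappa)^3\ll L^3\kappa^{-A}.
\]
Here we used $A>3$ and $h>\kappa/8$. A second application of the lemma, to these $L$ products, gives $N\ll L^6\kappa^{-A}$ such that $\nu^{*N}$ is flat modulo $d_1\cdots d_M/e$. This modulus is at least $q'q^{-1/5}$, so
\[
\|\nu^{*N}\|_2^2\le\|\nu^{*N}\|_\infty\la q^{-12/5}.
\]

Now $(T_e^*T_e)^N=\pi(\nu')$ for a complex measure $\nu'$ with $|\nu'|\le\nu^{*N}$. Parseval's identity gives
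\[
\|T_e\|^{4N}\le\frac{|G_q|}{\dim\pi}\,\|\nu'\|_2^2\la q^{-2/5}.
\]
Summing over $e$, and then over the patterns, we obtain
\[
\|\pi(\mu)\|\la q^{-\kappa/32}+q^{-1/(30N)},\qquad N\ll\kappa^{-A}\log^6(1/\kappa).
\]
Since $A>A_0$ was arbitrary, the logarithm can be absorbed in the exponent. This proves Theorem \ref{t3}, and with it Theorems \ref{t1} and \ref{t2}.

\end{document}
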